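\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ch}{Ch}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\RP}{{\mathbb R\mathbb P}}
\newcommand{\fa}{\mathfrak a}

\title{Lattice actions on surfaces without an invariant measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a lattice in a simple Lie group $G$ with finite center and real rank at least two. We classify, up to semiconjugacy, the actions of $\Gamma$ by $C^1$ diffeomorphisms on closed surfaces. If such an action has infinite image, then $G$ is locally isomorphic to $SL(3,\R)$, the surface is the sphere or the projective plane, and the action is semiconjugate to a projective action by a homotopy equivalence that is one-to-one over almost every point. No invariant measure is assumed, and $\Gamma$ may be uniform or not.

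For lattices in simple groups, this determines what becomes of the finiteness theorems of Polterovich and of Franks and Handel when the invariant measure is dropped. It also proves Zimmer's conjecture, in its form without invariant volume, for $C^1$ actions of lattices in $Sp(4,\R)$.
\end{abstract}

\section{Introduction and Notation}

Throughout, $G$ is a connected simple Lie group with finite center and real rank at least two, and $\Gamma\subset G$ is a lattice. The letter $S$ stands for a closed connected surface, possibly non-orientable, and $\Diff(S)$ for its group of $C^1$ diffeomorphisms. We regard $S^2$ as the space of rays in $\R^3$.

\begin{defn}
Suppose that $G$ is locally isomorphic to $SL(3,\R)$, and let $\rho:G\to SL(3,\R)$ be a covering homomorphism. A {\em projective action} of $\Gamma$ is either its action on $\RP^2$ through $\rho$, or its action on $S^2$ through $\gamma\mapsto\chi(\gamma)\rho(\gamma)$, where $\chi:\Gamma\to\{\pm1\}$ is a homomorphism.
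\end{defn}

The Zimmer program predicts that these are essentially the only infinite actions of $\Gamma$ on closed surfaces. Polterovich \cite{P} proved that smooth area preserving actions of non-uniform lattices on surfaces of genus at least two are finite. Franks and Handel \cite{FH} used distortion elements to treat $C^1$ actions of non-uniform lattices that preserve an arbitrary Borel probability measure. Their results cover orientable surfaces of positive genus and, when $\Gamma$ contains a Heisenberg group, the sphere.

For actions whose derivatives are H\"older continuous, much more is now known. Brown, Fisher and Hurtado \cite{BFH1,BFH2} proved Zimmer's conjecture, in its form without invariant volume, for split groups. See \cite{Zh,ABZ} for non-split groups. Brown, Rodriguez Hertz and Wang \cite{BRW2} showed that infinite actions of lattices in $SL(n,\R)$ on $(n-1)$-manifolds are projective. These theorems depend on the non-resonance principle of \cite{BRW1}, which matches Lyapunov exponents with roots of $G$. Its proof uses Pesin theory and the entropy formula of Ledrappier and Young, and neither is available for $C^1$ maps.

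In the $C^1$ category of \cite{FH}, the best general result is due to Brown, Damjanovi\'c and Zhang \cite{BDZ}, as extended to all lattices in \cite{BFH2}. An action is finite if the dimension of the manifold is less than the rank of $G$, or if it equals the rank and a volume is preserved. On surfaces this leaves open the lattices of rank two, among them the finite index subgroups of $SL(3,\Z)$ and $Sp(4,\Z)$. Rank two is also where the projective actions occur. Our main theorem covers all cases.

\begin{thm}\label{main}
Suppose that $\alpha:\Gamma\to\Diff(S)$ is a homomorphism with infinite image. Then:
\begin{enumerate}
\item $G$ is locally isomorphic to $SL(3,\R)$.
\item $S$ is homeomorphic to $S_0$, where $S_0=S^2$ or $S_0=\RP^2$.
\item There are a projective action $\alpha_0$ on $S_0$ and a continuous surjection $\pi:S\to S_0$ such that $\pi\circ\alpha(\gamma)=\alpha_0(\gamma)\circ\pi$ for all $\gamma\in\Gamma$. The map $\pi$ is a homotopy equivalence, and $\pi^{-1}(p)$ is a single point for Lebesgue almost every $p$.
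\end{enumerate}
\end{thm}

We record three consequences, which are proved in the last section. The first removes both the measure and the non-uniformity from the lattice results of \cite{FH}, for simple $G$.

\begin{cor}\label{cor: finite}
If $G$ is not locally isomorphic to $SL(3,\R)$, or if $S$ is neither the sphere nor the projective plane, then every homomorphism $\Gamma\to\Diff(S)$ has finite image.
\end{cor}

The bound of \cite{BDZ} agrees with the one in Zimmer's conjecture only when $G$ is locally isomorphic to $SL(n,\R)$. We obtain the conjectured bound for a group of another type.

\begin{cor}\label{cor: symplectic}
The least dimension of a closed manifold on which a lattice in $Sp(4,\R)$ has a $C^1$ action with infinite image is three.
\end{cor}

Finally, the invariant measure assumed in \cite{FH} is exactly what separates finite actions from infinite ones.

\begin{cor}\label{cor: measure}
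A homomorphism $\Gamma\to\Diff(S)$ has finite image if and only if it preserves a Borel probability measure.
\end{cor}

The proof does not try to match exponents with roots. We use \cite{BFH2} and \cite{BDZ} only to find a parabolic subgroup $Q$ and a measurable equivariant family of sinks in $S$, indexed by $G/Q$. An equivariant map from $G/Q$ to the manifold is also the central object in \cite{BRW2}. Here it has no regularity, and measurability alone does not prevent a flag manifold of large dimension from mapping injectively into a surface.

The new step is to use the basins of the sinks, which are open disks. Ergodicity of singular one-parameter subgroups forces certain sinks to lie in the same component of an intersection of basins. This allows us to transfer polygonal graphs from $G/Q$ to $S$. In section~\ref{s: graphs} we show that, unless $G/Q$ is a projective plane, this produces graphs in $S$ with more edges than Euler's formula permits. In section~\ref{s: proof} we transfer the edges of a cube, deduce that six basins cover $S$, and recover $\pi(y)$ from the list of basins that contain $y$.

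\begin{remark}
Some hypothesis on the factors of $G$ is needed. The group $PSL(2,\Z[\sqrt2])$, discussed in \cite{P} and \cite{FH}, is an irreducible lattice in a product of rank two and acts faithfully on the torus. We prove nothing about products, or about actions by homeomorphisms. We also leave the following open.
\end{remark}

\begin{ques}
Is the map $\pi$ of Theorem~\ref{main} always a homeomorphism?
\end{ques}

\section{The suspension}\label{s: suspension}

Until the last section we fix an action with infinite image and write it as $y\mapsto\gamma y$. If $S$ is not orientable, we replace it by its orientation cover. On this cover $\Gamma$ preserves orientation and commutes with the deck involution $\tau$. We return to the quotient at the end of section~\ref{s: proof}.

Choose a Riemannian distance $d$ on $S$, invariant under $\tau$ if $\tau$ is present. Choose a left invariant Riemannian metric on $G$, let $\mathcal F$ be a Dirichlet fundamental domain for $\Gamma$, and put $\delta(g)=\dist(g,\Gamma)$. For $g\in\gamma\mathcal F$ define
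\[
d_g(x,y)=d(\gamma^{-1}x,\gamma^{-1}y).
\]
The inclusion $\Gamma\to G$ is a quasi-isometric embedding \cite{LMR}, so
\begin{equation}\label{lip}
\log\Lip\big(\mathrm{id}:(S,d_g)\to(S,d_{g'})\big)\le C\big(1+\delta(g)+\dist(g,g')\big).
\end{equation}
The function $\delta$ is Lipschitz and is integrable on $\Gamma\backslash G$ (see section 4 of \cite{BDZ}). Hence, for any fixed $Y$ in the Lie algebra, $\delta(g\exp tY)=o(t)$ for almost every $g$.

\begin{remark}\label{tempered}
It follows from (\ref{lip}) that, for almost every $g$, exponential growth rates measured along the path $g\exp tY$ are unchanged if this path is replaced by one at bounded distance from it.
\end{remark}

The {\em suspension} is $\Gamma\backslash(G\times S)$, with the right $G$-action $(g,x)h=(gh,x)$. Let $A=\exp\fa$ be a maximal split torus, $W$ its Weyl group, and $M$ the compact factor of its centralizer. Suppose that $\mu$ is an $A$-invariant ergodic probability measure on the suspension that projects to Haar measure on $\Gamma\backslash G$. The Oseledets theorem provides two linear functionals $\lambda_1,\lambda_2$ on $\fa$, the {\em exponents} of $\mu$. For $\mu$-almost every $(g,x)$, the numbers $\lambda_i(Y)$ are the exponential growth rates of vectors of $T_xS$ in the metrics $d_{g\exp tY}$. Put
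\[
N_Y=\{n\in G:\ \exp(tY)\,n\exp(-tY)\to1\text{ as }t\to+\infty\}.
\]
We use the following known results.

\begin{thm}[\cite{BFH2}, \cite{BDZ}]\label{input}
There is a measure $\mu$ as above whose exponents are not both zero. It is not $G$-invariant. If $\lambda_1(Y)\le0$ and $\lambda_2(Y)\le0$, then $\mu$ is $N_Y$-invariant.
\end{thm}

Here are the precise sources. A $C^1$ action of $\Gamma$ with uniform subexponential growth of derivatives factors through a compact Lie group, and on a surface it is then finite by Margulis superrigidity. This is Proposition 5 together with Steps 2 and 3 in section 3 of \cite{BDZ}. So our action does not have such growth, and Theorem D of \cite{BFH2} supplies $\mu$ after passing to an ergodic component. A $G$-invariant measure would have zero exponents by Zimmer's cocycle superrigidity theorem (Theorem 1.4 of \cite{FM}), since the Lie algebra of $G$ has no non-trivial two-dimensional representation. The last assertion is Proposition 4 of \cite{BDZ}, a form of the Avila--Viana invariance principle, applied to the $\exp Y$-ergodic components of $\mu$.

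A {\em random set} is a measurable assignment of a compact or open set $J(g)\subset S$ to almost every $g\in G$, such that $J(\gamma g)=\gamma J(g)$. A statement about random sets and the metrics $d_g$ defines a subset of $\Gamma\backslash G$. We call its normalized Haar measure the {\em probability} of the statement. Identities between random sets are asserted for each fixed value of the parameters and for almost every $g$. We will use three facts repeatedly.
\begin{description}
\item[Stationarity.] Replacing $g$ by $gh$, for a fixed $h\in G$, preserves probabilities.
\item[Ergodicity.] An event that is invariant under an unbounded one-parameter subgroup has probability $0$ or $1$. This is Moore's theorem; see \cite{Z}.
\item[Continuity.] If $J$ is a compact random set, then $J(gh)\to J(g)$ in probability as $h\to1$, in the Hausdorff topology. This follows from Lusin's theorem. It applies equally to random subsets of the projectivized tangent bundle.
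\end{description}

\section{Sinks and their basins}\label{s: sinks}

If $Y\ne0$, then $N_Y$ and $N_{-Y}$ generate $G$. By Theorem~\ref{input}, no such $Y$ lies in the kernels of both exponents. Thus $G$ has rank two, and $\lambda_1,\lambda_2$ is a basis of $\fa^*$.

Choose a unit vector $H$ in the open cone
\[
\mathcal C=\{Y\in\fa:\ \lambda_1(Y)<0,\ \lambda_2(Y)<0\}.
\]
If $\mathcal C$ meets a Weyl chamber wall, choose $H$ on that wall. Put $a_t=\exp tH$.

For non-zero $Y\in\fa$, let $Y(\infty)$ be the corresponding point in the visual boundary of the symmetric space of $G$. Let $Q$ and $Q^-$ be the stabilizers of $(-H)(\infty)$ and $H(\infty)$. They are opposite parabolic subgroups, with unipotent radicals $N=N_H$ and $N^-=N_{-H}$. Their common Levi subgroup $L$ is the centralizer of $H$. They are minimal if $H$ is regular and maximal otherwise.

\begin{lemma}\label{Q invariant}
There is a $Q$-invariant probability measure $\nu$ on the suspension that projects to Haar measure and has exponents $\lambda_1,\lambda_2$ at almost every point. An element of $W$ preserves the set $\{\lambda_1,\lambda_2\}$ if and only if it fixes $H$.
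\end{lemma}

\begin{proof}
The measure $\mu$ is invariant under the group $Q_1$ generated by $A$ and the groups $N_Y$ with $Y$ near $H$. The group $M$ normalizes $Q_1$, and $Q=Q_1M$. Let $\nu$ be the average of $\mu$ over $M$, and also over $\tau$ if $\tau$ is present. Both commute with $A$, so the exponents do not change.

Suppose first that $H$ is regular. Then $\mathcal C$ lies in one open Weyl chamber, so only the identity of $W$ preserves $\mathcal C$. Suppose next that $H$ is fixed by a reflection $s$. This reflection is represented in $Q$, so it preserves $\nu$ and permutes the exponents. Since the exponents form a basis, at most two elements of $W$ permute them. These must be $1$ and $s$.
\end{proof}

When all exponents are negative, the stable manifold theorem needs no H\"older condition. We include the standard argument, since our cocycle may be unbounded.

\begin{lemma}\label{contraction}
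For $\nu$-almost every $(g,x)$, there is a neighborhood of $x$ whose $d_{ga_t}$-diameter tends to zero exponentially as $t\to+\infty$.
\end{lemma}

\begin{proof}
Consider the derivative of $\mathrm{id}:(S,d_g)\to(S,d_{ga_n})$. Let $f_{n,r}(g,x)$ be the logarithm of its largest norm on the closed $d_g$-ball of radius $r$ about $x$. By (\ref{lip}), for each $n$ these functions are dominated by one integrable function. The action is $C^1$, so they decrease to $f_{n,0}$ as $r\to0$. Moreover $f_{n,0}/n$ converges in $L^1(\nu)$ to $\max_i\lambda_i(H)<0$.

Passing to Birkhoff limits under $a_n$ preserves both convergences. So for almost every $(g,x)$ there are $n$ and $r>0$ such that the Birkhoff limit of $f_{n,r}$ is negative. The $j$th Birkhoff sum is then at most $C-cj$, for some $C,c>0$. By induction on $j$, the $d_g$-ball of radius $re^{-C}$ about $x$ lies in the $d_{ga_{jn}}$-ball of radius $re^{-cj}$. Remark~\ref{tempered} takes care of the intermediate times.
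\end{proof}

\begin{prop}\label{basins}
There are an integer $k\ge1$, a random set $\phi(g)$ with $k$ points, and an open random set $B(g)$, with the following properties.
\begin{enumerate}
\item $\phi(gh)=\phi(g)$ if $h\in Q$, and $\phi(gh)\cap\phi(g)=\emptyset$ if $h\notin Q$.
\item $B(g)$ has $k$ components. Each is an open disk containing exactly one point of $\phi(g)$. The $d_{ga_t}$-diameter of any compact subset of a component tends to zero exponentially.
\item $B(gh)=B(g)$ if $h\in Q^-$. If $\psi\subset\phi$ is an $a_t$-invariant random set and $n\in N^-$, then $\psi(g)$ and $\psi(gn)$ meet the same components of $B(g)$.
\item If $J$ is an $a_t$-invariant compact random set with $J\subset B$, then $J\subset\phi$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\nu_g$ be the conditional measures of $\nu$ on $S$. They satisfy $\nu_{gq}=\nu_g$ for $q\in Q$. We first show that they have atoms, arguing as in \cite{RW}. There is a set $\Lambda$ of positive $\nu$-measure on which the constants of Lemma~\ref{contraction} are uniform and the contracted neighborhood has $\nu_g$-measure at least some $\varepsilon>0$. For almost every $(g,x)\in\Lambda$, we have $(ga_{-j},x)\in\Lambda$ for infinitely many $j>0$. Thus arbitrarily small $d_g$-balls about $x$ have measure at least $\varepsilon$, and $x$ is an atom.

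Let $\phi(g)$ be the set of atoms of largest mass. It is $Q$-invariant, and by ergodicity it has constant cardinality $k\ge1$.

By the Bruhat decomposition, it suffices to prove the rest of (1) when $h$ represents an element $w\in W$ with $wH\ne H$. If $x\in\phi(g)\cap\phi(gh)$, then the exponents at $(g,x)$ are both $\{\lambda_1,\lambda_2\}$ and $\{w\lambda_1,w\lambda_2\}$. This contradicts Lemma~\ref{Q invariant}.

Call $x$ and $y$ {\em $g$-asymptotic} if $d_{ga_t}(x,y)\to0$ exponentially. Let $B(g)$ be the union of the $g$-asymptotic classes of the points $x\in\phi(g)$. By Lemma~\ref{contraction} and recurrence, there are a small $r>0$ and times $t_j\to\infty$ such that the closed $d_{ga_{t_j}}$-ball $D_j$ of radius $r$ about $x$ shrinks exponentially. Each $D_j$ is a closed disk, and the class of $x$ is $\bigcup_jD_j$. Also $D_j$ lies in the interior of $D_{j'}$ for all large $j'$. So the class is an open disk, and its compact subsets shrink exponentially. If $k>1$, the least $d_{ga_t}$-distance between two points of $\phi(g)=\phi(ga_t)$ is positive and has a law independent of $t$. Hence these points lie in different classes. This proves (2).

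By Remark~\ref{tempered}, the $g$-asymptotic and $gh$-asymptotic relations agree when $h\in Q^-$. In particular $B$ is $L$-invariant. Now let $\psi$ be as in (3); its cardinality is constant by ergodicity. Let $p(n)$ be the probability that $\psi(g)$ and $\psi(gn)$ meet the same components of $B(g)$. Continuity gives $p(n)\to1$ as $n\to1$, and stationarity gives $p(n)=p(a_{-t}na_t)$. Therefore $p(n)=1$ for all $n\in N^-$. Taking $\psi=\phi$ shows that $B$ is $N^-$-invariant. This proves (3).

For (4), let $R(g)=\sup_{y\in J(g)}d_g(y,\phi(g))$, with $R(g)=0$ if $J(g)$ is empty. By (2), $R(ga_t)\to0$ almost surely. Stationarity implies that $R=0$.
\end{proof}

We identify $G/Q$ and $G/Q^-$ with the orbits of $(-H)(\infty)$ and $H(\infty)$. For $\xi=hQ$ and $\eta=h'Q^-$, define
\[
\Phi_\xi(g)=\phi(gh),\qquad B_\eta(g)=B(gh').
\]
We usually omit $g$. If $\xi$ and $\eta$ are antipodal, then we may take $h=h'$. In that case each component of $B_\eta$ contains exactly one point of $\Phi_\xi$.

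\section{Drawing graphs in $S$}\label{s: graphs}

The Tits boundary of the symmetric space is a bipartite graph of diameter $m$ and girth $2m$, where $2m=|W|$ and $m\in\{3,4,6\}$. Its edges are the {\em chambers}. Its circuits of length $2m$ are the {\em apartments}, and they are the $G$-translates of $\fa(\infty)$. A path of at most $m+1$ chambers without backtracking lies in an apartment. The set $\Ch(v)$ of chambers at a vertex $v$ is the boundary of a rank one symmetric space, so it is a sphere of positive dimension. The unipotent radical of the stabilizer of $v$ fixes $\Ch(v)$ pointwise and is transitive on the vertices opposite to $v$. See \cite{AB} and \cite{E} for background.

Each closed chamber $c$ contains exactly one point $u(c)$ of $G/Q$. It is an interior point if $Q$ is minimal and a vertex if $Q$ is maximal. We write $\Phi_c=\Phi_{u(c)}$. A vertex that does not belong to $G/Q$ will be called a {\em line}.

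For each line $v$, choose an opposite vertex $\hat v$. Let $b_T$ be the unit speed one-parameter group of transvections along a geodesic from $\hat v$ to $v$. It does not depend on the choice of geodesic, and it fixes $\Ch(v)$ and $\Ch(\hat v)$ pointwise.

For $c_0\in\Ch(v)$, there is a unique path of $m$ chambers from $v$ to $\hat v$ that begins with $c_0$. Let $\eta(c_0)$ be the point of $G/Q^-$ in its last chamber. Two such paths form an apartment. Hence $\eta(c_0)$ is antipodal to $u(c)$ for every $c\in\Ch(v)$ other than $c_0$.

\begin{lemma}\label{arcs}
Let $v$ be a line, let $F\subset\Ch(v)$ be finite and non-empty, and let $c,c'$ lie in the same component of $\Ch(v)\setminus F$. Then almost surely there are $k$ paths in
\[
O=\bigcap_{c_0\in F}B_{\eta(c_0)}
\]
that join the points of $\Phi_c$ bijectively to those of $\Phi_{c'}$.
\end{lemma}

\begin{proof}
For $c\notin F$, the $k$ points of $\Phi_c$ lie in distinct components of the open set $O$. Consider the event that $\Phi_c$ and $\Phi_{c'}$ meet the same components of $O$. It is invariant under $b_T$, so it has probability $0$ or $1$. By continuity, this probability tends to $1$ as $c'\to c$. Thus having probability $1$ is an equivalence relation on $\Ch(v)\setminus F$ whose classes are open.
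\end{proof}

We may choose these paths measurably for $g\in\mathcal F$, for instance as broken geodesics with corners in a fixed countable dense set. We then extend the choice equivariantly. The union $J(g)$ of the paths is a compact random set, which we call a {\em connection of type $(v,F)$} from $c$ to $c'$.

Since $b_T$ fixes $c$ and $c'$, the random set $J^T(g)=J(gb_T)$ is again a connection from $c$ to $c'$. The next lemma shows that this operation pulls connections apart.

\begin{lemma}\label{disjoint}
Let $J$ and $J'$ be connections of types $(v,F)$ and $(v',F')$. Suppose that some apartment has consecutive chambers $c_0,c_1,\dots,c_j,c_{j+1}$, with $j\le m$, such that
\[
v=c_0\cap c_1,\quad v'=c_j\cap c_{j+1},\quad c_0\in F,\quad c_{j+1}\in F',\quad u(c_1)\ne u(c_j).
\]
Then the probability that $J^T$ and $(J')^T$ are disjoint tends to $1$ as $T\to\infty$.
\end{lemma}

\begin{proof}
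We will find a single metric in which $J^T$ is very close to $\Phi_{c_1}$ and $(J')^T$ is very close to $\Phi_{c_j}$.

By stationarity we may translate all the data, and so assume that the apartment is $\fa(\infty)$. Let $V,U,U',V'\in\fa$ be the unit vectors pointing to $v,u(c_1),u(c_j),v'$. They are distinct and occur in this order on an arc of length at most $\pi$. Hence both $V$ and $-V'$ are positive combinations of $U$ and $-U'$. Adding these two relations, we find $\kappa,\kappa'>0$ such that
\[
V-\kappa U=V'-\kappa'U'.
\]
Call this vector $Y$.

Let $n$ be the element of the unipotent radical of the stabilizer of $v$ that takes $\hat v$ to $(-V)(\infty)$. Then $nb_Tn^{-1}=\exp TV$. Since $n$ fixes $c_0$, we also have $n\eta(c_0)=(-U)(\infty)$. So the random set $J_0(g)=J(gn)$ is contained in $B_{(-U)(\infty)}(g)$, and
\[
J^T(g)=J_0\big(g\exp(TV)\,n_T\big),\qquad n_T=\exp(-TV)\,n^{-1}\exp(TV)\longrightarrow1.
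\]

For $h\in G$ and $s>0$, put
\[
R(g;h,s)=\sup\big\{d_{g\exp(-sU)}(y,\Phi_{c_1}(g)):\ y\in J_0(gh)\big\}.
\]
Choose, measurably, a compact neighborhood of $J_0(g)$ in $B_{(-U)(\infty)}(g)$. By continuity it contains $J_0(gh)$ with probability tending to $1$ as $h\to1$. By Proposition~\ref{basins}(2) and Remark~\ref{tempered}, it shrinks to $\Phi_{c_1}(g)$ in the metrics $d_{g\exp(-sU)}$. Therefore $R(g;h,s)\to0$ in probability as $h\to1$ and $s\to\infty$ jointly.

By stationarity, $R(g\exp TV;n_T,\kappa T)\to0$ in probability. The random set $\Phi_{c_1}$ is $A$-invariant. So this says that, in the metric $d_{g\exp TY}$, the greatest distance from a point of $J^T(g)$ to $\Phi_{c_1}(g)$ tends to zero in probability. The same argument applies to $(J')^T$ and $\Phi_{c_j}$, in the same metric.

The sets $\Phi_{c_1}$ and $\Phi_{c_j}$ are $A$-invariant, and they are disjoint by Proposition~\ref{basins}(1). Hence their $d_{g\exp TY}$-distance is positive and has a law independent of $T$. The lemma follows.
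\end{proof}

\begin{prop}\label{plane}
We have $m=3$, and $Q$ is maximal.
\end{prop}

\begin{proof}
Suppose not. Let $n$ be large. Let $\mathcal K$ be the graph obtained from the complete graph on $\{1,\dots,n\}$ by cutting each edge into three edges.

Assign a chamber to each vertex of $\mathcal K$. For almost every assignment, the chambers at the two ends of each edge are opposite. They are then joined by two minimal galleries, one of each type, and we select one by fixing its type in advance. Thus the gallery of an edge is a generic translate of a fixed gallery. For fixed chambers $c$ and $c'$, the chamber $hc$ is opposite to $c'$ for almost every $h\in G$. So we can choose the assignment to have the following property: if $e$ and $e'$ are disjoint edges of $\mathcal K$, then every chamber in the gallery of $e$ is opposite to every chamber in the gallery of $e'$.

Consider two consecutive chambers $c,c'$ of one of the galleries, with common vertex $v$. If $v$ is not a line, then $\Phi_c=\Phi_{c'}$. If $v$ is a line, choose an arc in $\Ch(v)$ from $c$ to $c'$. Cut these finitely many arcs into short subarcs, which we call {\em pieces}.

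Let $\sigma\subset\Ch(v)$ and $\sigma'\subset\Ch(v')$ be pieces that come from disjoint edges of $\mathcal K$. The vertices $v$ and $v'$ lie in opposite chambers, so their distance $j$ is $m-1$ or $m$. If $Q$ is minimal, then $j\ge2$. If $Q$ is maximal, then $m\in\{4,6\}$ and $v,v'$ have the same type, so $j=m\ge4$. In both cases, $u(c_1)\ne u(c_j)$ for any shortest path $c_1,\dots,c_j$ from $v$ to $v'$.

We claim that some shortest path extends to consecutive chambers $c_0,\dots,c_{j+1}$ of an apartment with $c_0\notin\sigma$ and $c_{j+1}\notin\sigma'$. If $j=m-1$, take any $c_0\notin\sigma\cup\{c_1\}$ at $v$ and any $c_{j+1}\notin\sigma'\cup\{c_j\}$ at $v'$. If $j=m$, the shortest paths from $v$ to $v'$ define a homeomorphism $\Ch(v)\to\Ch(v')$. Only finitely many pairs $v,v'$ occur. So, provided the pieces were cut short enough, there is $c_0\notin\sigma$ whose image $c_{m+1}$ is not in $\sigma'$. The shortest path through these two chambers, together with any other shortest path, is the required apartment. This proves the claim.

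For each piece $\sigma\subset\Ch(v)$, let $F(\sigma)$ be the finite set of chambers $c_0$ chosen as $\sigma'$ varies. We use the same apartment for $(\sigma,\sigma')$ and $(\sigma',\sigma)$. Since $\sigma$ misses $F(\sigma)$, Lemma~\ref{arcs} gives a connection $J_\sigma$ of type $(v,F(\sigma))$ between the endpoints of $\sigma$.

By Lemma~\ref{disjoint}, there are $T$ and $g$ such that $J^T_\sigma(g)$ and $J^T_{\sigma'}(g)$ are disjoint whenever $\sigma$ and $\sigma'$ come from disjoint edges. Concatenating, we obtain for each edge of $\mathcal K$ a family of $k$ paths in $S$. They join bijectively the $k$-point sets attached to the two ends of the edge. Families that belong to disjoint edges are disjoint.

For $1\le i\le n$, let $S_i$ be the union of the families of the $n-1$ edges at $i$. It is compact and has at most $k$ components, and the sets $S_i$ are pairwise disjoint. For each pair $i<i'$, choose one path in the family of the middle edge between $i$ and $i'$. These paths are pairwise disjoint. Each joins $S_i$ to $S_{i'}$ and misses every other $S_l$.

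Now thicken the components of the sets $S_i$ slightly, to disjoint connected subsurfaces. Replace each chosen path by a nearby polygonal arc, and shorten it so that it runs from the thickened $S_i$ to the thickened $S_{i'}$ and meets the subsurfaces only at its endpoints. Inside each subsurface, join these endpoints by a tree, and then collapse the trees. The result is a simple graph embedded in $S$, with at most $kn$ vertices and with $\binom n2$ edges. If $e(S)$ is the Euler characteristic of $S$, then Euler's formula gives
\[
\binom n2\le3\big(kn-e(S)\big).
\]
This is false for large $n$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s: proof}

By Proposition~\ref{plane}, the restricted root system of $G$ is of type $A_2$. So $G/Q$ is the projective plane over the real numbers, the complex numbers, the quaternions or the octonions. The spheres $\Ch(v)$ have dimension $1$, $2$, $4$ or $8$ accordingly.

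Let $\Gamma_0\subset\Gamma$ be the orientation preserving subgroup. In this section random sets are only required to be $\Gamma_0$-equivariant, and probabilities are computed in $\Gamma_0\backslash G$.

The next lemma plays the cyclic order of a triple against ergodicity, as in Ghys's theorem on circle actions \cite{G}. Here the circle is the set of tangent lines at a sink.

\begin{lemma}\label{real}
There is a covering homomorphism $\rho:G\to SL(3,\R)$ for which $Q$ is the stabilizer of a point $[p_0]\in\RP^2$. There is also a random set $\psi\subset\phi$ such that, for $q\in Q$,
\[
\psi(gq)=\begin{cases}\psi(g)&\text{if $q$ fixes the ray $p_0$,}\\ \phi(g)\setminus\psi(g)&\text{if $q$ reverses it.}\end{cases}
\]
\end{lemma}

\begin{proof}
Let $Y\in\fa$ be a non-zero vector orthogonal to $H$. By Lemma~\ref{Q invariant}, the reflection $s$ that fixes $H$ interchanges $\lambda_1$ and $\lambda_2$. Hence $\lambda_1(Y)=-\lambda_2(Y)\ne0$. For $x\in\phi(g)$, let $E(g,x)\subset T_xS$ be the line that is exponentially contracted along $g\exp tY$ as $t\to+\infty$.

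The group $L$ acts on the sphere $\Sigma=\Ch((-H)(\infty))$, transitively on ordered pairs of distinct points. Let $z_0\in\Sigma$ be the chamber of $\fa(\infty)$ on the side of $Y$. Its stabilizer in $L$ fixes $Y(\infty)$. By Remark~\ref{tempered}, the line
\[
E_z(g,x)=E(gl,x),\qquad z=lz_0,\quad l\in L,
\]
depends only on $z$. If $z\ne z'$, write $(z,z')=l(z_0,sz_0)$. Then $E_z$ and $E_{z'}$ are the two Oseledets lines at $(gl,x)$, so they are distinct.

For a triple $\mathbf z=(z_1,z_2,z_3)$ of distinct points of $\Sigma$, let $\psi_{\mathbf z}(g)$ be the set of $x\in\phi(g)$ at which $E_{z_1},E_{z_2},E_{z_3}$ are in positive cyclic order. This set is $a_t$-invariant, because $a_t$ acts trivially on $\Sigma$. So the event $\psi_{\mathbf z}=\psi_{\mathbf z'}$ has probability $0$ or $1$. By continuity, this probability tends to $1$ as $\mathbf z'\to\mathbf z$. Thus $\psi_{\mathbf z}$ depends only on the component of $\mathbf z$ in the space of distinct triples.

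Interchanging $z_1$ and $z_2$ replaces $\psi_{\mathbf z}$ by its complement in $\phi$. The space of triples is therefore disconnected, and $\Sigma$ is a circle. So the adjoint group of $G$ is $SL(3,\R)$. This gives $\rho$, after composing with the inverse transpose if necessary.

Fix $\mathbf z$ and let $\psi=\psi_{\mathbf z}$. For $l\in L$ we have $\psi(gl)=\psi_{l\mathbf z}(g)$. Moreover $l$ preserves the orientation of $\Sigma$ exactly when it fixes the ray $p_0$. This proves the formula for $q\in L$. For $n\in N$, both $\psi(gn)$ and $\psi(g)$ are subsets of $\phi(g)$. The probability that they are equal tends to $1$ as $n\to1$, and it is unchanged when $n$ is replaced by $a_tna_{-t}$. Hence it equals $1$.
\end{proof}

This proves part (1) of the theorem. We now let $G$ act on $\R^3$ and its dual through $\rho$.

For a ray $p=hp_0$, put $\Psi_p(g)=\psi(gh)$. Then $\Phi_p:=\Phi_{[p]}$ is the disjoint union of $\Psi_p$ and $\Psi_{-p}$, each of which has $k/2$ points. The points of $G/Q^-$ are the projective lines $\ker f$, where $f$ is a non-zero linear form. Write $B_f=B_{\ker f}$ and $Z_f=S\setminus B_f$.

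Let $U_f$ be the union of the components of $B_f$ that meet $\Psi_p$, where $f(p)>0$. The hemisphere $\{f>0\}$ is an orbit of the unipotent radical of the stabilizer of $\ker f$. So, by Proposition~\ref{basins}(3), the set $U_f$ does not depend on $p$. Thus
\begin{equation}\label{sides}
B_f=U_f\sqcup U_{-f},\qquad \Psi_p\subset U_f\ \text{ if }f(p)>0.
\end{equation}

If $f(p)\ne0$, let $a^{p,f}_t$ be the conjugate of $a_t$ that corresponds to the antipodal pair $([p],\ker f)$. Up to positive scalars, it fixes $p$, every vector in $\ker f$, the form $f$, and every form that vanishes at $p$. Proposition~\ref{basins}(4) now reads as follows.
\begin{itemize}
\item[$(*)$] An $a^{p,f}_t$-invariant compact random subset of $B_f$ is contained in $\Phi_p$.
\end{itemize}
If $f(q)=0$, we can apply $(*)$ to $\Phi_q\cap B_f$. Since $\Phi_q\cap\Phi_p=\emptyset$, we get
\begin{equation}\label{on line}
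\Phi_q\subset Z_f\ \text{ if }f(q)=0.
\end{equation}

\begin{lemma}\label{cube}
The surface $S$ is a sphere, and $k=2$. If $f_1,f_2,f_3$ are linearly independent, then almost surely $S=B_{f_1}\cup B_{f_2}\cup B_{f_3}$.
\end{lemma}

\begin{proof}
Use the $f_i$ as coordinates, and let $I=[-1,1]^3$. For each vertex $\epsilon$ of $I$, choose a ray $p_\epsilon$ in the open octant that contains $\epsilon$. We make the choice generic, in the following sense: if $\epsilon$ and $\epsilon'$ are adjacent and agree in coordinates $i$ and $j$, then the projective line $v$ through $p_\epsilon$ and $p_{\epsilon'}$ misses the point $\hat v=\ker f_i\cap\ker f_j$.

Apply Lemma~\ref{arcs} with this $v$ and $\hat v$, and with $F$ consisting of the two points where $v$ meets $\ker f_i$ and $\ker f_j$. Then $O=B_{f_i}\cap B_{f_j}$, and the segment from $p_\epsilon$ to $p_{\epsilon'}$ misses $F$. In view of (\ref{sides}), we obtain paths in $U_{\epsilon_if_i}\cap U_{\epsilon_jf_j}$ that join $\Psi_{p_\epsilon}$ bijectively to $\Psi_{p_{\epsilon'}}$.

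These bijections define a covering of the $1$-skeleton of $I$. A path that follows them around a face $\{f_i=\pm1\}$ stays in one component of $B_{f_i}$. That component contains only one point of each $\Phi_{p_\epsilon}$, so the path closes up. Hence the covering is trivial.

Choose one sheet. The components of the $B_{f_i}$ are disks, so this sheet extends to a map $\theta:\partial I\to S$ that sends the face $\{f_i=\pm1\}$ into a single component $D_i^\pm$ of $U_{\pm f_i}$.

Let $D$ be the union of the six disks $D_i^\pm$. It is a connected open subset of $S$. Define $\beta:D\to\R^3\setminus\{0\}$ by
\[
\beta_i(y)=d(y,S\setminus D_i^+)-d(y,S\setminus D_i^-).
\]
On the face $\{f_i=\pm1\}$, the function $\beta_i\circ\theta$ has sign $\pm$. So the straight line homotopy from $\beta\circ\theta$ to the inclusion of $\partial I$ avoids the origin. Thus $\pi_2(D)\ne0$. The only connected orientable surface with this property is the sphere. Therefore $D$ is a sphere, and $D=S$.

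Finally, let $p$ be a ray in $\ker f_2\cap\ker f_3$. By (\ref{on line}), $\Phi_p\subset D_1^+\cup D_1^-$. Each of these two disks contains exactly one point of $\Phi_p$, so $k=2$.
\end{proof}

The disks $U_f$ now play the role of the hemispheres $\{f>0\}$. The next lemma shows that they satisfy the same inclusions.

\begin{lemma}\label{convex}
If $f_1$ and $f_2$ are linearly independent, then almost surely $U_{f_1}\cap U_{f_2}\subset U_{f_1+f_2}$.
\end{lemma}

\begin{proof}
Let $p$ be a ray in $\ker f_1\cap\ker f_2$, and choose $f$ with $f(p)\ne0$. By Lemma~\ref{cube}, the compact set $Z_{f_1}\cap Z_{f_2}$ lies in $B_f$. So $(*)$ and (\ref{on line}) give
\begin{equation}\label{two lines}
Z_{f_1}\cap Z_{f_2}=\Phi_p.
\end{equation}
The same holds for any two independent forms and their common kernel.

Put $f_3=-f_1-f_2$ and $X=Z_{f_3}\cap U_{f_1}\cap U_{f_2}$. We claim that $X$ is empty. By (\ref{two lines}),
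\[
X\cup\Phi_p=Z_{f_3}\setminus(U_{-f_1}\cup U_{-f_2}),
\]
so this set is compact. Again by (\ref{two lines}), $X\cap Z_f\subset\Phi_q$, where $q$ is a ray in $\ker f_3\cap\ker f$. The numbers $f_1(q)$ and $f_2(q)$ are non-zero and have opposite signs. By (\ref{sides}), no point of $\Phi_q$ lies in $U_{f_1}\cap U_{f_2}$. Hence $X\cup\Phi_p\subset B_f$, and $(*)$ gives $X\subset\Phi_p$. Since $\Phi_p$ misses $U_{f_1}$, the claim follows. It remains true when the indices $1,2,3$ are permuted.

It remains to show that the open set $X'=U_{f_1}\cap U_{f_2}\cap U_{f_3}$ is empty. Let $y\notin\Phi_p$ lie in its closure. Then $y$ lies in no $U_{-f_i}$, and by (\ref{two lines}) it lies in at most one $Z_{f_i}$. So it lies in at least two of the $U_{f_i}$. By the claim it lies in the third as well. Thus $X'$ is open and closed in the connected surface $S\setminus\Phi_p$. It misses $U_{-f_1}$, so it is empty.
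\end{proof}

\noindent{\bf Conclusion of the proof.}
The sets $U_f(g)$ and $\Psi_p(g)$ depend only on $gf$ and $gp$. So we may write them as $U(gf)$ and $\Psi(gp)$. Here $U(f)$ is an open disk and $\Psi(p)$ is a point of $S$. They are defined for almost every $f$ and $p$, they are $\Gamma_0$-equivariant, and $U(f)$ depends only on the ray of $f$. By Fubini's theorem, what we have proved takes the following form.
\begin{itemize}
\item[(a)] $U(f)\cap U(-f)=\emptyset$ for almost every $f$. For almost every $(f_1,f_2,f_3)$, the six sets $U(\pm f_i)$ cover $S$.
\item[(b)] $U(f_1)\cap U(f_2)\subset U(f_1+f_2)$ for almost every $(f_1,f_2)$.
\item[(c)] $\Psi(p)\in U(f)$ for almost every $(p,f)$ with $f(p)>0$.
\end{itemize}

Let $y$ be any point of $S$, and consider the cone $P_y=\{f:y\in U(f)\}$. By (a), $P_y$ and $-P_y$ partition the dual space up to a null set. Let $P'$ be the cone of Lebesgue density points of $P_y$.

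If $f_1,f_2\in P'$, then the convolution of the indicator function of $P_y$ with itself is positive (possibly infinite) near $f_1+f_2$. By (b), almost every point at which this convolution is positive belongs to $P_y$. So a neighborhood of $f_1+f_2$ lies in $P'$. It follows that $P'$ is an open convex cone. It is disjoint from $-P'$, and $P'\cup(-P')$ has full measure. Hence $P'$ is an open half-space. We define $\pi(y)\in S^2$ to be the unique ray such that
\[
P_y=\{f:\ f(\pi(y))>0\}\quad\text{up to a null set.}
\]

Suppose that $y_n\to y$. The sets $U(f)$ are open, so each $f\in P_y$ lies in $P_{y_n}$ for all large $n$. Therefore $f(p)\ge0$ for almost every $f\in P_y$ and every limit point $p$ of the sequence $\pi(y_n)$. This forces $p=\pi(y)$. Thus $\pi$ is continuous. It is $\Gamma_0$-equivariant by construction. By (c), $\pi(\Psi(p))=p$ for almost every $p$, so $\pi$ is surjective.

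We claim that, for almost every $f$,
\begin{equation}\label{hemisphere}
\pi^{-1}\{f>0\}\subset U(f).
\end{equation}
By (b), almost every $f$ satisfies $U(f_1)\cap U(f-f_1)\subset U(f)$ for almost every $f_1$. If $f(\pi(y))>0$, then the set of $f_1$ for which both $f_1$ and $f-f_1$ lie in $P_y$ has positive measure. This proves the claim.

Now fix $p$ and $f$ with $f(p)>0$. The compact random set $\pi^{-1}(gp)$ is $a_t^{p,f}$-invariant, and by (\ref{hemisphere}) it lies in $U_f(g)$. By $(*)$ it is the single point $\Psi_p(g)$. So almost every fiber of $\pi$ is a point.

By (\ref{hemisphere}) and (a), we have $f\circ\pi\ge0$ on $U(f)$ for almost every $f$. Let $\theta$ be the map constructed in Lemma~\ref{cube} for a typical $g$, and represent rays by unit vectors. On the face $\{f_i=\pm1\}$, we then have $\pm f_i\circ g^{-1}\circ\pi\circ\theta\ge0$. So the straight line homotopy from $g^{-1}\circ\pi\circ\theta$ to the inclusion of $\partial I$ avoids the origin. Hence $\pi$ has degree $\pm1$, and it is a homotopy equivalence.

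It remains to deal with orientation. The sets $\phi$ and $B$ and the lines $E_z$ are equivariant under all of $\Gamma$. If $\gamma$ reverses orientation, then it reverses the cyclic orders in Lemma~\ref{real}. So $U(\gamma f)=\gamma U(-f)$, and $\pi(\gamma y)=-\rho(\gamma)\pi(y)$. This proves the theorem when the original surface is orientable, with $\chi$ the orientation character.

Otherwise, $\phi$, $B$ and the lines $E_z$ are invariant under $\tau$, because $\nu$ is. The involution $\tau$ reverses orientation, so in the same way $\pi\circ\tau=-\pi$. The original surface $S/\tau$ is a projective plane, and $\pi$ descends to the required map $S/\tau\to\RP^2$. \qed

\section{Applications of the main theorem}

\noindent{\bf Proof of Corollary~\ref{cor: finite}.}
An action with infinite image would contradict part (1) or part (2) of Theorem~\ref{main}. \qed

\bigskip

\noindent{\bf Proof of Corollary~\ref{cor: symplectic}.}
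The lattice acts on $\RP^3$ with infinite image. For the lower bound, pass to a finite index subgroup that preserves each component of the manifold. Its action on a component of dimension two is finite by Corollary~\ref{cor: finite}. So is its action on a circle, as one sees by taking the product with the trivial action on a second circle. \qed

\bigskip

\noindent{\bf Proof of Corollary~\ref{cor: measure}.}
A finite group preserves a probability measure. Conversely, suppose that an action with infinite image preserves one. By Theorem~\ref{main}, the lattice $\rho(\Gamma)\subset SL(3,\R)$ then preserves a probability measure on $\RP^2$. This lattice is unbounded, and its finite index subgroups act irreducibly by the Borel density theorem. This contradicts Furstenberg's lemma (section 3.2 of \cite{Z}). \qed

\end{document}
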